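\documentclass[11pt]{article}
\usepackage[margin=26mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{rigidity}{Theorem R}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Every two-coloring of the plane contains\\ every non-equilateral triangle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the 1975 conjecture of Erd\H{o}s, Graham, Montgomery, Rothschild, Spencer and Straus that every two-coloring of the plane contains a monochromatic congruent copy of every non-equilateral triangle. No regularity of the coloring is assumed. As part of the proof we extend OpenAI's rigidity theorem from algebraic distances to all real distances. It follows that, for every $d\ge2$ and every set of forbidden distances, a finite coloring of $\R^d$ avoiding those distances can be made measurable without adding colors. It also follows that in every finite coloring of the plane one color realizes all sufficiently large distances, which disproves a conjecture of Bukh. Finally, we prove that $\chi(\R^3)\ge8$.
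\end{abstract}

\section{Introduction}

\subsection{Monochromatic triangles}

A \emph{triangle} is a set of three distinct points, possibly collinear. Color the plane in alternating red and blue half-open strips of width $\sqrt3/2$. Then no equilateral triangle of side $1$ is monochromatic \cite{EGI}. In the papers that founded Euclidean Ramsey theory, Erd\H{o}s, Graham, Montgomery, Rothschild, Spencer and Straus conjectured that equilateral triangles are the only ones that a two-coloring can avoid \cite[Conjecture 3]{EGIII}.

For arbitrary colorings the conjecture was known only for special families. These include the families in \cite{EGIII}, right triangles (Shader \cite{Shader}), and three equally spaced collinear points (Currier, Moore and Yip \cite{CMY}). Jel\'inek, Kyn\v{c}l, Stola\v{r} and Valla \cite{JKSV} proved it for polygonal colorings and for colorings with a closed color class. For measurable colorings, Shkredov \cite{Shkredov} proved it under restrictions on the side lengths. We prove the full conjecture.

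\begin{theorem}\label{thm:triangle}
Every two-coloring of $\R^2$ contains a monochromatic congruent copy of every non-equilateral triangle. It also contains monochromatic equilateral triangles of all side lengths, with at most one exception.
\end{theorem}

\subsection{Removing measurability}

OpenAI \cite{OpenAI} recently proved $\chi(\R^2)\ge6$. The proof passes from arbitrary colorings to measurable ones by means of a rigidity theorem for the plane of algebraic numbers. Hoff, Hu and Liu \cite{HHL} have applied that theorem to Ramsey problems for configurations with algebraic coordinates. An arbitrary coloring has no continuity, so a triangle with a transcendental ratio of sides cannot simply be approximated by algebraic ones. We remove the restriction to algebraic numbers. Below, $J_0$ is the Bessel function of order zero.

\begin{theorem}\label{thm:radial}
Let $\phi:\R^2\to\C$ be positive definite and rotation-invariant, but not assumed measurable. Then there is a positive measure $\nu$ on $[0,\infty)$, of mass at most $\phi(0)$, such that
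\[
 \phi(z)=\int J_0(s|z|)\,d\nu(s)\qquad\text{for all }z\ne0 .
\]
In particular, $\phi$ is continuous away from the origin.
\end{theorem}

For measurable $\phi$ this is a theorem of Crum \cite{Crum}. For algebraic $z$ it follows from \cite{OpenAI}, as noted in \cite{HHL}.

For $D\subseteq(0,\infty)$, a coloring is \emph{$D$-proper} if no two points of the same color have their distance in $D$.

\begin{theorem}\label{thm:transfer}
Let $d\ge2$, let $k$ be a positive integer, and let $D\subseteq(0,\infty)$ be arbitrary. If $\R^d$ has a $D$-proper $k$-coloring, then it has a Lebesgue measurable $D$-proper $k$-coloring.
\end{theorem}

For $D=\{1\}$ this was proved for $d=3$ by Koshelev, Kupavskii and Voronov \cite{KKV}, and for $d=2$ in \cite{OpenAI} (see \cite[Corollary 8.2]{KKV}). Davies \cite{Davies} proved it for $d\ge4$ when $D$ is finite and its elements have rational squares. He remarked that some algebraic condition on $D$ might be necessary. The reason is Bukh's conjecture \cite{Bukh} that any algebraically independent set of distances can be avoided with finitely many colors. There are unbounded algebraically independent sets, so the next statement disproves that conjecture.

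\begin{corollary}\label{cor:large}
In every finite coloring of $\R^2$, some color class realizes all sufficiently large distances.
\end{corollary}

For measurable colorings this is due to Furstenberg, Katznelson and Weiss \cite{FKW}. For arbitrary colorings, Davies \cite{Davies} obtained monochromatic pairs in $\R^4$ at all large distances with rational square.

Our last result concerns the chromatic number $\chi(\R^3)$, the least number of colors in a $\{1\}$-proper coloring of space. The best previous lower bound was $7$, obtained in \cite{KKV} from the measurable bound of de Oliveira Filho and Vallentin \cite{OFV}. The following is new even for measurable colorings.

\begin{theorem}\label{thm:eight}
$\chi(\R^3)\ge8$.
\end{theorem}

We do not determine $\chi(\R^2)$ or $\chi(\R^3)$ exactly.

\subsection{The external input}

Identify $\R^2$ with $\C$. Let $\T$ be the unit circle and $\A\subset\C$ the field of algebraic numbers. Let $\widehat\A$ be the compact group of all homomorphisms $\gamma:(\A,+)\to\T$. Let $\mathcal C\subset\widehat\A$ be the Borel subgroup of characters $a\mapsto e^{i\xi\cdot a}$ with $\xi\in\R^2$. Apart from classical results, we use only the following theorem.

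\begin{rigidity}[OpenAI {\cite[Theorem 2.3]{OpenAI}}]
Suppose a Borel probability measure on $\widehat\A$ gives $\mathcal C$ measure zero and is invariant under $\gamma\mapsto\gamma(u\,\cdot)$ for every $u\in\A\cap\T$. Then it is Haar measure. In particular, $\gamma(1)$ has mean zero.
\end{rigidity}

Theorem~\ref{thm:triangle} is proved in Sections~\ref{sec:radial}--\ref{sec:triangle}. It has two main new ingredients. One is a zero--one law for rotation-invariant random subspaces (Lemma~\ref{lem:zeroone}), which gives Theorem~\ref{thm:radial}. The other is that a measurable two-coloring cannot avoid an isosceles triangle whose apex angle is an irrational multiple of $\pi$ (Proposition~\ref{prop:isosceles}). Sections~\ref{sec:distances} and~\ref{sec:eight} prove the remaining results.

Throughout, $\sigma$ denotes the uniform probability measure on a unit circle or sphere. Inner products are linear in the second argument.

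\section{Radial positive definite functions}\label{sec:radial}

Let $L\subset\C$ be a countable algebraically closed field that is stable under complex conjugation. Every complex number lies in such a field, and $\A\subseteq L$. Put $K=L\cap\T$. Then
\begin{equation}\label{eq:twounits}
 \text{every $z\in L$ with $|z|\le2$ is a sum of two elements of $K$.}
\end{equation}
For $z\ne0$ the two elements are $z/2\pm i(z/|z|)\sqrt{1-|z|^2/4}$. In particular, $K$ generates $L$ as an additive group.

\begin{lemma}\label{lem:zeroone}
Let $S$ be a random $\A$-linear subspace of $L$, with all the events $\{z\in S\}$ measurable. Suppose that $uS$ has the same law as $S$ for every $u\in K$. Then almost surely $S=\{0\}$ or $S=L$.
\end{lemma}

\begin{proof}
Fix $z\in L$, $u\in K$ and $n\ge1$. For $w\in L$ define the event
\[
 G(w)=\{w\in S,\ u^nw\in S,\ uw\notin S\}.
\]
We first show that $\PP(G(z))=0$. For each root of unity $\zeta$ put
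\[
 b_\zeta=\frac{2\zeta u-1}{2-\zeta u}.
\]
Since $|2x-1|=|2-x|$ when $|x|=1$, we have $b_\zeta\in K$. Hence $\PP(G(b_\zeta z))=\PP(G(z))$. Moreover,
\begin{equation}\label{eq:blaschke}
 2^nb_\zeta-\zeta^nu^nb_\zeta
 =(2\zeta u-1)\sum_{j=0}^{n-1}2^{n-1-j}(\zeta u)^j
 =\sum_{j=0}^n c_j\zeta^ju^j,
\end{equation}
where $c_0=-2^{n-1}$, $c_n=2$, and $c_j=3\cdot2^{n-1-j}$ for $0<j<n$. These coefficients are nonzero and do not depend on $\zeta$.

Suppose that $G(b_\zeta z)$ occurs for $n+1$ distinct values of $\zeta$. By \eqref{eq:blaschke}, $\sum_j c_j\zeta^ju^jz\in S$ for each of them. The Vandermonde matrix $(\zeta^j)$ is invertible over $\A$, so $u^jz\in S$ for $0\le j\le n$. In particular $z,uz\in S$. For any one of these $\zeta$ we then get
\[
 \zeta u\,b_\zeta z=2b_\zeta z-(2\zeta u-1)z\in S,
\]
which contradicts $G(b_\zeta z)$. So at most $n$ of the events $G(b_\zeta z)$ occur at once. There are infinitely many of them, all of probability $\PP(G(z))$. This probability is therefore zero.

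The sequence $(\one_{\{u^nz\in S\}})_{n\ge0}$ is stationary. By Poincar\'e recurrence, almost surely $z\in S$ implies $u^nz\in S$ for some $n\ge1$. By the above, applied for every $n$, almost surely $z\in S$ implies $uz\in S$. There are countably many pairs $(z,u)$, so almost surely $KS\subseteq S$. By \eqref{eq:twounits}, $S$ is then an ideal of the field $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:radial}]
We may assume $\phi(0)=1$. Fix $L$ as above. By Bochner's theorem for the discrete group $L$, there is a random character $\gamma:L\to\T$ with $\phi(z)=\E\,\gamma(z)$ for all $z\in L$. Its law is unique, and so is invariant under $\gamma\mapsto\gamma(u\,\cdot)$ for $u\in K$.

For $z\in L$ define $\gamma_z\in\widehat\A$ by $\gamma_z(a)=\gamma(az)$, and put
\[
 S=\{z\in L:\gamma_z\in\mathcal C\}.
\]
Since $\gamma_{z+z'}=\gamma_z\gamma_{z'}$ and $\gamma_{az}=\gamma_z(a\,\cdot)$, this is an $\A$-linear subspace. Replacing $\gamma$ by $\gamma(u\,\cdot)$ replaces $S$ by $u^{-1}S$. Thus Lemma~\ref{lem:zeroone} applies: almost surely $S=\{0\}$ outside the $K$-invariant event $\mathcal E=\{S=L\}$.

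Let $z\ne0$. If $\PP(\mathcal E^c)>0$, the law of $\gamma_z$ conditioned on $\mathcal E^c$ satisfies the hypotheses of Theorem~R. So in every case $\E[\gamma(z)\one_{\mathcal E^c}]=0$. Hence $\phi$ agrees on $L\setminus\{0\}$ with the positive definite function
\[
 \psi_L(z)=\E[\gamma(z)\one_{\mathcal E}],\qquad \psi_L(0)\le1.
\]

Put $N(z)=\norm{(\gamma(z)-1)\one_{\mathcal E}}_{L^2}$. This function is subadditive and $K$-invariant. On $\mathcal E$ we have $\gamma_1\in\mathcal C$, so $N(1/n)\to0$ by dominated convergence. If $|z|\le2/n$, then $z=(u+u')/n$ with $u,u'\in K$, and so $N(z)\le2N(1/n)$. Since $|\psi_L(z)-\psi_L(z')|\le N(z-z')$, the function $\psi_L$ is uniformly continuous. It therefore extends to a continuous positive definite function $\psi$ on $\C$.

The extension agrees with $\phi$ on the dense set $\A\setminus\{0\}$, so it does not depend on $L$. Hence $\psi=\phi$ on all of $\C\setminus\{0\}$. By Bochner's theorem on $\R^2$, $\psi$ is the Fourier transform of a positive measure of mass $\psi(0)\le1$. Averaging over rotations gives the stated formula.
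\end{proof}

\section{From arbitrary colorings to measurable ones}\label{sec:model}

We follow the plan of \cite{OpenAI,KKV}: randomize the coloring, project onto the continuous vectors, and take a sample. The next lemma is a form of the decomposition of de Leeuw and Glicksberg \cite{dLG}.

Let $(T_x)_{x\in\R^m}$ be a unitary representation on a Hilbert space $H$, not assumed continuous. Let
\[
 H_c=\{v\in H:\norm{T_xv-v}\to0\text{ as }x\to0\}.
\]
This is a closed subspace invariant under every $T_x$. Let $P$ be the orthogonal projection onto it.

\begin{lemma}\label{lem:hull}
Let $v,w\in H$.
\begin{enumerate}
\item[(a)] For every $\delta>0$, $Pv$ lies in the closed convex hull $W_\delta$ of $\{T_sv:|s|<\delta\}$.
\item[(b)] If $x\mapsto\ip{w}{T_xv}$ is continuous at $x_0$, then
$\ip{w}{T_{x_0}v}=\ip{w}{T_{x_0}Pv}=\ip{Pw}{T_{x_0}Pv}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v_\delta$ be the element of least norm in $W_\delta$. By convexity,
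\begin{equation}\label{eq:convex}
 \norm{y-v_\delta}^2\le\norm{y}^2-\norm{v_\delta}^2\qquad(y\in W_\delta).
\end{equation}
As $\delta\downarrow0$, the norms $\norm{v_\delta}$ increase and are bounded by $\norm v$. By \eqref{eq:convex}, $v_\delta$ converges to a vector $v_0$ lying in every $W_\delta$. If $|s|<\delta$, then $T_sv_0\in T_sW_{\delta-|s|}\subseteq W_\delta$. Hence $\norm{T_sv_0-v_\delta}^2\le\norm{v_0}^2-\norm{v_\delta}^2$, and it follows that $v_0\in H_c$. For $h\in H_c$,
\[
 |\ip{h}{v_0-v}|\le\norm v\sup_{|s|<\delta}\norm{T_{-s}h-h}\longrightarrow0\qquad(\delta\to0).
\]
Thus $v_0=Pv$, which proves (a).

By (a), $\ip{w}{T_{x_0}Pv}$ lies in the closed convex hull of $\{\ip{w}{T_{x_0+s}v}:|s|<\delta\}$ for every $\delta$. This gives the first equality in (b). The second holds because $T_{x_0}Pv\in H_c$.
\end{proof}

Now let $c:\R^d\to\{1,\dots,k\}$ be any coloring, with $d\ge2$. Write $\R^d=\C\times\R^{d-2}$. Let $\Gamma$ be the group generated by all translations and the rotations of the factor $\C$. It is solvable, and hence amenable as a discrete group. Let $\Omega$ be the closure of $\{c\circ\tau:\tau\in\Gamma\}$ in the compact space $\{1,\dots,k\}^{\R^d}$. By amenability, $\Omega$ carries a $\Gamma$-invariant Radon probability measure $\mu$. We write $\omega$ for a random coloring with law $\mu$. Every nonempty open subset of $\Omega$ meets the orbit of $c$, which gives the following property.

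\begin{itemize}
\item[(M1)] If, with positive probability, $\omega$ gives color $i$ to all points of a finite set $V$, then $c$ gives color $i$ to all points of some congruent copy of $V$.
\end{itemize}

On $L^2(\mu)$ put $(T_xv)(\omega)=v(\omega(\cdot+x))$. Let $X_i=\one_{\{\omega(0)=i\}}$, so that $T_xX_i=\one_{\{\omega(x)=i\}}$. Define
\[
 p_i(x)=T_xPX_i .
\]
By Lemma~\ref{lem:hull}(a), $0\le p_i(x)\le1$. Since $P1=1$, we have $\sum_ip_i(x)=1$.

The map $x\mapsto p_i(x)$ is uniformly continuous into $L^2(\mu)$. So there is a jointly measurable function $p_i(x,\omega)$, Borel in $x$, that represents $p_i(x)$ for every $x$. To construct it, round $x$ to a point $x_n$ of a grid so fine that $\norm{p_i(x_n)-p_i(x)}\le2^{-n}$ for all $x$. Fix representatives at the countably many grid points, and take the upper limit as $n\to\infty$.

Let $c_\omega(x)$ be the least index $i$ that maximizes $p_i(x,\omega)$. This is jointly measurable, and each $c_\omega$ is a Borel coloring. For each fixed $x$, the selected weight is almost surely at least $1/k$. This gives a second property.

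\begin{itemize}
\item[(M2)] If $V$ is finite and $\E\prod_{x\in V}p_i(x)=0$ for every $i$, then almost surely $V$ is not monochromatic under $c_\omega$.
\end{itemize}

\section{Isosceles triangles in measurable colorings}\label{sec:measurable}

We need two standard facts. For the second, see also \cite{BBM}.

\begin{lemma}\label{lem:rotation}
Let $\lambda\in\T$ not be a root of unity. If $F\in L^2(\T)$ and $F(\lambda u)=-F(u)$ for almost every $u$, then $F=0$ almost everywhere.
\end{lemma}

\begin{proof}
The Fourier coefficients satisfy $(\lambda^n+1)\widehat F(n)=0$, and $\lambda^n\ne-1$ for every integer $n$.
\end{proof}

\begin{lemma}\label{lem:sobolev}
Let $U$ be a connected open subset of $\R^2$ or $S^2$. Let $g$ be a real function in the Sobolev space $H^{1/2}_{\rm loc}(U)$, and let $\Theta:\R\to\R$ be Lipschitz. If $\Theta\circ g$ is integer-valued almost everywhere, then it is constant almost everywhere.
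\end{lemma}

\begin{proof}
Work on a small disc $B$ in a coordinate chart, and multiply $g$ by a smooth cutoff equal to $1$ near $\overline B$. Then $\int|\xi||\widehat g(\xi)|^2\,d\xi<\infty$. The quantity $|e^{ih\cdot\xi}-1|^2/|h|$ is at most $2|\xi|$ and tends to zero as $h\to0$. By Plancherel and dominated convergence, $\norm{g(\cdot+h)-g}_2^2=o(|h|)$. Since $F=\Theta\circ g$ is integer-valued near $\overline B$,
\[
 \int_B|F(x+h)-F(x)|\,dx\le\int_B|F(x+h)-F(x)|^2\,dx=o(|h|).
\]
So the distributional gradient of $F$ vanishes on $B$. As $U$ is connected, $F$ is constant.
\end{proof}

Irrational rotations of circles appear in Falconer's work on measurable colorings \cite{Falconer}. Weak limits of colorings along circles, and the Fourier decay of $\sigma$, are used in \cite{OpenAI}. The next proof draws on these ideas.

\begin{proposition}\label{prop:isosceles}
Let $\lambda\in\T$ not be a root of unity, and let $f:\C\to\{-1,1\}$ be Borel. Then the set of $(x,u)\in\C\times\T$ with $f(x)=f(x+u)=f(x+\lambda u)$ has positive measure.
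\end{proposition}

\begin{proof}
Suppose this set is null. For every $x\in\C$ define
\[
 g(x)=\int_\T f(x+u)\,d\sigma(u),\qquad
 q(x)=\int_\T|f(x+u)+f(x+\lambda u)|\,d\sigma(u).
\]
Lemma~\ref{lem:rotation}, applied to $u\mapsto f(x+u)$, shows that
\begin{equation}\label{eq:qpos}
 q(x)>0\quad\text{for \emph{every} }x\in\C.
\end{equation}
If three signs $f_0,f_1,f_2$ are not all equal, then $|f_1+f_2|=-f_0(f_1+f_2)$. Our assumption therefore gives
\begin{equation}\label{eq:qfg}
 q=-2fg\quad\text{almost everywhere.}
\end{equation}

\emph{Step 1: the essential infimum of $q$ on the disc $B=\{|x|<2\}$ is zero.}
Otherwise, \eqref{eq:qfg} gives $\eta>0$ such that $|g|\ge\eta$ and $f=-\operatorname{sign}g$ almost everywhere on $B$. Thus $f$ is a Lipschitz function of $g$ there. Since $\widehat\sigma(\xi)=J_0(|\xi|)=O(|\xi|^{-1/2})$, we have $g\in H^{1/2}_{\rm loc}$. By Lemma~\ref{lem:sobolev}, $f$ is constant almost everywhere on $B$. Then $g=f$ almost everywhere on the unit disc, and \eqref{eq:qfg} gives $q=-2$ there. This is absurd.

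\emph{Step 2: a sequence of circles on which $f$ tends weakly to zero.}
By Fubini, almost every center $x$ has the property that \eqref{eq:qfg} holds at $x+u$ for almost every $u\in\T$. By Step 1, we can choose such centers $x_n\in B$ with $q(x_n)\to0$. Put $F_n(u)=f(x_n+u)$. Pass to a subsequence so that $x_n\to x_*$ and $F_n\to F$ weakly in $L^2(\T)$. Since
\[
 \norm{F_n+F_n(\lambda\,\cdot)}_1=q(x_n)\to0,
\]
we have $F(\lambda\,\cdot)=-F$. By Lemma~\ref{lem:rotation}, $F=0$.

\emph{Step 3: the limiting circle.}
The sum of two independent uniform points of $\T$ has an absolutely continuous law in the plane. Also $f(x_n+\cdot)\to f(x_*+\cdot)$ locally in measure. Hence
\[
 \delta_n:=\iint|f(x_n+u+v)-f(x_*+u+v)|\,d\sigma(u)\,d\sigma(v)\longrightarrow0 .
\]
In $L^1(\T)$ we have
\[
 \norm{g(x_n+\cdot)-g(x_*+\cdot)}_1\le\delta_n,\qquad
 \norm{q(x_n+\cdot)-q(x_*+\cdot)}_1\le2\delta_n .
\]
Using \eqref{eq:qfg} on the circle about $x_n$, we conclude that
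\begin{align*}
 \int q(x_*+u)\,d\sigma(u)
 &=\lim_n\int q(x_n+u)\,d\sigma(u)
  =-2\lim_n\int F_n(u)\,g(x_n+u)\,d\sigma(u)\\
 &=-2\lim_n\int F_n(u)\,g(x_*+u)\,d\sigma(u)=0 .
\end{align*}
This contradicts \eqref{eq:qpos}.
\end{proof}

\section{Proof of the triangle conjecture}\label{sec:triangle}

Let $c$ be any two-coloring of the plane, and apply Section~\ref{sec:model} with $d=k=2$. Put $Y=X_1-X_2$. The function $z\mapsto\ip{Y}{T_zY}$ is positive definite, rotation-invariant, and equal to $1$ at the origin. Write it as $\phi(|z|)$.

For numbers $y_1,y_2,y_3$ we have the identity
\begin{equation}\label{eq:cubic}
 \prod_{j=1}^3\frac{1+y_j}2+\prod_{j=1}^3\frac{1-y_j}2
 =\frac{1+y_1y_2+y_2y_3+y_1y_3}{4}.
\end{equation}
So a triangle with sides $r_1,r_2,r_3$ is monochromatic under $\omega$ with probability
\[
 \tfrac14\bigl(1+\phi(r_1)+\phi(r_2)+\phi(r_3)\bigr).
\]
Taking equilateral triangles shows that $\phi(r)\ge-1/3$ for every $r>0$. By (M1), if $c$ contains no monochromatic copy of a triangle, then all three of its side lengths lie in
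\[
 Z=\{r>0:\phi(r)=-1/3\}.
\]
Both assertions of Theorem~\ref{thm:triangle} therefore follow once we show that $Z$ has at most one element. Suppose that $a<b$ both lie in $Z$, and put $t=b/a>1$.

\medskip
\emph{Step 1: $t<1.6$.}
We use standard values of $J_0$ \cite[Chapter 9]{AS}. It decreases from $1$ to its minimum $-0.4027\ldots$ at $3.83\ldots$, and then increases until $7.01\ldots$. Its later local minima are all at least $-0.2498$. Also $J_0(3)=-0.2600\ldots$ and $J_0(4.8)=-0.2404\ldots$. Hence, on $[0,\infty)$,
\[
 J_0\ge-0.403\ \text{ everywhere},\qquad J_0\ge-0.261\ \text{ outside }(3,4.8).
\]
If $t\ge1.6$, then $sa$ and $sb$ cannot both lie in $(3,4.8)$. So $J_0(sa)+J_0(sb)\ge-0.664$ for all $s\ge0$. Theorem~\ref{thm:radial} then gives $\phi(a)+\phi(b)\ge-0.664>-2/3$, a contradiction.

\medskip
\emph{Step 2: an irrational angle.}
Since $1<t<2$, there are isosceles triangles with sides $(a,a,b)$ and $(b,b,a)$. Their apex angles $\theta$ and $\theta'$ satisfy
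\[
 t=2\sin(\theta/2),\qquad 1/t=2\sin(\theta'/2).
\]
We claim that at least one of these angles is an irrational multiple of $\pi$.

Otherwise each of $t$ and $1/t$ has the form $\zeta+\zeta^{-1}$ for a root of unity $\zeta$. Both are then algebraic integers with all conjugates in $[-2,2]$. So every conjugate $\tau$ of $t$ is real and satisfies $1/2\le|\tau|\le2$. It follows that the algebraic integer
\[
 v=(t-1/t)^2-1
\]
has all its conjugates in $[-1,5/4]$. On this interval $|x^3-x|<1$. The algebraic integer $v^3-v$ thus has norm of absolute value less than $1$, so it is zero, and $v\in\{-1,0,1\}$. But $1<t<1.6$ gives $0<t-1/t<1$, so $-1<v<0$. This proves the claim.

\medskip
\emph{Step 3: a measurable coloring.}
By Step 2 there is a triangle $\{0,r,\lambda r\}$ with all side lengths in $Z$, where $r>0$ and $\lambda\in\T$ is not a root of unity. Put $p(x)=p_1(x)-p_2(x)=T_xPY$. By Theorem~\ref{thm:radial} and Lemma~\ref{lem:hull}(b),
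\[
 \E[p(x)p(y)]=\phi(|x-y|)\qquad(x\ne y).
\]
We have $p_1=(1+p)/2$ and $p_2=(1-p)/2$. For every copy $V=\{x,x+ru,x+\lambda ru\}$ of the triangle, \eqref{eq:cubic} therefore gives
\[
 \E\prod_{y\in V}p_1(y)+\E\prod_{y\in V}p_2(y)=\tfrac14\bigl(1-\tfrac13-\tfrac13-\tfrac13\bigr)=0 .
\]
Both terms are nonnegative, so both vanish. By (M2) and Fubini, there is an $\omega$ such that, for almost every $(x,u)\in\C\times\T$, the set $V$ is not monochromatic under the Borel coloring $c_\omega$. After rescaling by $r$, this contradicts Proposition~\ref{prop:isosceles}. Theorem~\ref{thm:triangle} is proved. \qed

\section{Arbitrary sets of distances}\label{sec:distances}

Use the notation of Section~\ref{sec:model}, and put
\[
 \phi_i(x)=\ip{X_i}{T_xX_i}=\PP(\omega(0)=\omega(x)=i).
\]

\begin{proof}[Proof of Corollary~\ref{cor:large}]
Take $d=2$ and choose $i$ with $m=\E X_i>0$. The function $\phi_i-m^2$ is the correlation function of $X_i-m$, so it is positive definite and rotation-invariant. Let $\nu$ be its measure from Theorem~\ref{thm:radial}. Since $J_0$ tends to zero at infinity, $\phi_i(x)\to m^2+\nu(\{0\})>0$ as $|x|\to\infty$. Now apply (M1).
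\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Let $c$ be $D$-proper. By (M1), $\phi_i(x)=0$ whenever $|x|\in D$. Write points as $(z,y)\in\C\times\R^{d-2}$. Let $P_0$ be the projection of Lemma~\ref{lem:hull} for the representation $z\mapsto T_{(z,0)}$.

If $v\in L^2(\mu)$ is invariant under the rotations of $\C$, then Theorem~\ref{thm:radial} applies to $z\mapsto\ip{v}{T_{(z,0)}v}$. Both $X_i$ and $T_{(0,-y)}X_i$ are invariant. By polarization,
\[
 z\longmapsto\phi_i(z,y)=\ip{T_{(0,-y)}X_i}{T_{(z,0)}X_i}
\]
is continuous on $\C\setminus\{0\}$. Lemma~\ref{lem:hull}(b) gives $\phi_i(z,y)=\ip{X_i}{T_{(z,y)}P_0X_i}$ for $z\ne0$. Hence, for all $y$ and all nonzero $z,z'$,
\begin{equation}\label{eq:equi}
 |\phi_i(z,y)-\phi_i(z',y)|\le\norm{T_{(z-z',0)}P_0X_i-P_0X_i}.
\end{equation}

Next we use the sphere deformation of \cite{KKV}. Let $x_0=(z_0,y_0)$ with $z_0\ne0$ and $|x_0|\in D$. For $(z,y)$ near $x_0$, let $z'$ be the positive multiple of $z$ with $|(z',y)|=|x_0|$. Then $\phi_i(z',y)=0$, and $z-z'\to0$ as $(z,y)\to x_0$. By \eqref{eq:equi}, $\phi_i$ is continuous at $x_0$ as a function on $\R^d$. Lemma~\ref{lem:hull}(b) now gives $\E[p_i(0)p_i(x_0)]=0$. By the $L^2$ continuity of $p_i$ and translation invariance,
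\[
 \E[p_i(x)p_i(x+v)]=0\qquad(x\in\R^d,\ |v|\in D).
\]

Choose a countable dense subset $W$ of $\{v:|v|\in D\}$. By (M2) and Fubini, there is an $\omega$ such that the color classes $B_i$ of $c_\omega$ have $B_i\cap(B_i+v)$ null for all $i$ and all $v\in W$. Let $A_i$ be the set of points where $B_i$ has density one. These Borel sets are disjoint and cover almost all of $\R^d$. If $x,x'\in A_i$, then $B_i\cap(B_i+v)$ has positive measure for every $v$ near $x'-x$. Hence $|x'-x|\notin D$.

We color the remaining null set as in \cite{Davies,KKV}. Let $V\subset\R^d$ be finite. Most shifts $s$ in a sufficiently small ball about $0$ satisfy $x+s\in A_i$ for all $i$ and all $x\in V\cap A_i$. Almost all shifts satisfy $V+s\subseteq\bigcup_iA_i$. A shift with both properties gives a $D$-proper coloring of $V$ with color $i$ on $V\cap A_i$. By compactness of $\{1,\dots,k\}^{\R^d}$, there is a $D$-proper coloring of $\R^d$ with color $i$ on all of $A_i$. Its classes differ from the $A_i$ by null sets, so they are Lebesgue measurable.
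\end{proof}

\section{Three-space needs eight colors}\label{sec:eight}

Call a set \emph{independent} if it contains no two points at distance $1$. We show that the unit sphere needs five measurable colors. We then show that in a measurable coloring of space, three colors are almost absent from some unit sphere.

For $y\in S^2$, let $C(y)=\{z\in S^2:|z-y|=1\}$, and let $Mh(y)$ be the mean of $h$ over $C(y)$. On spherical harmonics of degree $n$, the operator $M$ acts by the Legendre value $P_n(1/2)=O(n^{-1/2})$. So $M$ maps $L^2(S^2)$ into $H^{1/2}(S^2)$ and is compact on $L^2(S^2)$.

\begin{lemma}\label{lem:sphere}
There are no nonnegative $w_1,\dots,w_4\in L^2(S^2)$ with $\sum_iw_i=1$ and $\ip{w_i}{Mw_i}=0$ for all $i$.
\end{lemma}

\begin{proof}
Suppose they exist. Color each point by the least $i$ with $w_i>0$. Then almost no unit pair is monochromatic. Let $B_i$ be the set of points where color $i$ has density one. These Borel sets are disjoint and cover almost all of $S^2$.

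Each $B_i$ is independent. Indeed, let $z,z'\in B_i$, and let $R$ be a Haar-random rotation conditioned to have angle less than $\varepsilon$. Each of $Rz$ and $Rz'$ lies within $\varepsilon$ of its original position and has probability density $O(\varepsilon^{-2})$. So both have color $i$ with probability tending to $1$ as $\varepsilon\to0$. If $|z-z'|=1$, this gives a positive measure of monochromatic unit pairs.

Put $h_i=\one_{B_i}$, so that $h_i\,Mh_i=0$ everywhere. Call $y$ \emph{full} if $\sum_iMh_i(y)=1$. Almost every point is full. The circle $C(y)$ has radius $\sqrt3/2$, and a unit chord subtends the angle $\alpha=\arccos(1/3)$. Since $2\cos\alpha$ is not an algebraic integer, $\alpha/\pi$ is irrational. By Lemma~\ref{lem:rotation}, two of the sets $B_i$ cannot cover almost all of $C(y)$. Thus
\begin{equation}\label{eq:full}
 \text{at a full point $y$, at most one of the numbers $Mh_i(y)$ is zero.}
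\end{equation}

On the other hand, for every $\eta>0$ there is a set of positive measure on which two of the functions $Mh_i$ are less than $\eta$. If not, then $h_i=\max(0,1-Mh_i/\eta)$ almost everywhere. By Lemma~\ref{lem:sobolev}, some $B_i$ would then have full measure, which is impossible.

After relabeling, we can therefore choose full points $y_n\to y$ with $Mh_1(y_n)+Mh_2(y_n)\to0$. Choose rotations $R_n$ tending to the identity with $R_ny=y_n$. Pass to a subsequence along which each $h_i\circ R_n$ converges weakly in $L^2(C(y))$ to some $v_i\ge0$. Then $v_1=v_2=0$ and $v_3+v_4=1$.

Let $z$ be uniform on $C(y)$, and let $z'$ be uniform on $C(z)$. The law of $z'$ is invariant under rotations about $y$, and $z'\cdot y=\frac14+\frac34\cos\theta$ with $\theta$ uniform. So this law is absolutely continuous on $S^2$. It follows that almost every $z\in C(y)$ is full, and that
\[
 \norm{(Mh_i)\circ R_n-Mh_i}_{L^1(C(y))}\le\E\,|h_i(R_nz')-h_i(z')|\longrightarrow0 .
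\]
Passing to the limit in $(h_i\,Mh_i)\circ R_n=0$ gives $v_i\,Mh_i=0$ almost everywhere on $C(y)$. By \eqref{eq:full}, $v_3v_4=0$ almost everywhere.

Thus $v_3$ and $v_4$ are indicator functions. When indicators converge weakly to an indicator, their norms converge, so the convergence is strong. Let $\rho$ be the rotation of $C(y)$ through $\alpha$. The identity $h_i(R_nz)h_i(R_n\rho z)=0$ now passes to the limit and gives $v_i\cdot(v_i\circ\rho)=0$. So $F=v_3-v_4$ takes the values $\pm1$ and satisfies $F\circ\rho=-F$. This contradicts Lemma~\ref{lem:rotation}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eight}]
Suppose $\chi(\R^3)\le7$. By \cite{KKV}, or by Theorem~\ref{thm:transfer}, there are disjoint independent Borel sets $A_1,\dots,A_7$ covering almost all of $\R^3$. Put
\[
 g_i(x)=\int_{S^2}\one_{A_i}(x+u)\,d\sigma(u).
\]
Then $g_i=0$ on $A_i$, and $\sum_ig_i=1$ almost everywhere. Since $\widehat\sigma(\xi)=\sin|\xi|/|\xi|$, we have $g_i\in H^1_{\rm loc}(\R^3)$. Hence $e=\sum_i|\nabla g_i|^2$ is locally integrable.

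\medskip
\emph{Step 1: a square with small energy.}
We claim that there is a height $t$ such that the square $Q=[0,2]^2\times\{t\}$ satisfies
\begin{equation}\label{eq:energy}
 \kappa(\varepsilon):=\sup_{x\in Q}\frac1\varepsilon\int_{B(x,\varepsilon)}e\longrightarrow0\qquad(\varepsilon\to0).
\end{equation}
Choose $t$ so that $e(\cdot,t)$ is locally integrable and $t$ is a Lebesgue point of $s\mapsto\int_Je(\cdot,s)$ for every open square $J\subset\R^2$ with rational vertices. Almost every $t$ qualifies. Given $\delta>0$, cover $[0,2]^2$ by finitely many such squares with $\int_Je(\cdot,t)<\delta$. For small $\varepsilon$, every ball in \eqref{eq:energy} lies in one of the boxes $J\times(t-\varepsilon,t+\varepsilon)$. So $\limsup\kappa(\varepsilon)\le2\delta$, which proves the claim.

Let $f_i^\varepsilon(x)$ and $g_i^\varepsilon(x)$ be the means of $\one_{A_i}$ and $g_i$ over $B(x,\varepsilon)$. The closed sets
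\[
 U_i^\varepsilon=\{x\in Q:f_i^\varepsilon(x)\ge1/7\}
\]
cover $Q$. By the Poincar\'e inequality, for $x\in Q$ the mean of $|g_i-g_i^\varepsilon(x)|^2$ over $B(x,\varepsilon)$ is at most $C_0\kappa(\varepsilon)$, where $C_0$ is an absolute constant. Since $g_i$ vanishes on $A_i$,
\begin{equation}\label{eq:small}
 g_i^\varepsilon(x)^2\le7C_0\,\kappa(\varepsilon)\qquad(x\in U_i^\varepsilon).
\end{equation}

\emph{Step 2: for small $\varepsilon$, every component of $U_i^\varepsilon$ has diameter less than $2$.}
This step is a version of the exclusion by connected sets in \cite{OpenAI}. Suppose that $\varepsilon_n\to0$ and that a component of $U_i^{\varepsilon_n}$ contains points $a_n,b_n$ with $|a_n-b_n|\ge2$. We may assume $a_n\to a$. Every neighborhood of $a$ meets $A_i$ in positive measure, so $A_i$ has a density point $y$ with $|y-a|<1/2$. For large $n$ we have $|a_n-y|<1<|b_n-y|$. The component therefore contains a point $z_n$ with $|z_n-y|=1$. Since $A_i$ is disjoint from $A_i+(z_n-y)$,
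\[
 f_i^{\varepsilon_n}(z_n)+f_i^{\varepsilon_n}(y)\le1 .
\]
The first term is at least $1/7$ and the second tends to $1$, a contradiction.

\medskip
\emph{Step 3: three colors disappear.}
A compact set whose components have diameter less than $2$ splits into finitely many disjoint closed pieces of diameter less than $2$. Indeed, each component has a relatively clopen neighborhood of diameter less than $2$. Split each $U_i^\varepsilon$ in this way.

Lebesgue's covering theorem \cite{HW} says that if finitely many closed sets cover a square and none meets two opposite sides, then three of them have a common point. It applies to our pieces. Pieces of the same color are disjoint, so some point of $Q$ lies in three different sets $U_i^\varepsilon$.

Along a sequence $\varepsilon_n\to0$ we may assume that these three colors are $5,6,7$. By \eqref{eq:energy} and \eqref{eq:small}, the mean of $g_5+g_6+g_7$ over the corresponding ball tends to zero. So we can choose points $x_n$ with
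\[
 \sum_{i=1}^7g_i(x_n)=1,\qquad g_5(x_n)+g_6(x_n)+g_7(x_n)\longrightarrow0 .
\]
Put $w_{i,n}(u)=\one_{A_i}(x_n+u)$ for $u\in S^2$. Pass to a subsequence along which each $w_{i,n}$ converges weakly in $L^2(S^2)$ to some $w_i\ge0$. Then $w_5=w_6=w_7=0$ and $w_1+\dots+w_4=1$. Independence gives $\ip{w_{i,n}}{Mw_{i,n}}=0$. Since $M$ is compact, $Mw_{i,n}\to Mw_i$ in norm, and so $\ip{w_i}{Mw_i}=0$. This contradicts Lemma~\ref{lem:sphere}.
\end{proof}

\end{document}
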